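\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\M}{\mathrm M}
\newcommand{\cstu}{\mathrm C^*_u}
\newcommand{\bu}{\mathrm B^p_u}
\newcommand{\bql}{\mathrm B^p_{ql}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sum}{\mathrm{Sum}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{Bijective rigidity beyond bounded geometry and Hilbert space}
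\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two metric spaces with isomorphic uniform Roe algebras are bijectively coarsely equivalent, with no assumption of local finiteness. The same holds for two arbitrary coarse spaces as soon as one of them is uniformly locally finite. Both results are proved for $\ell_p$ uniform Roe algebras, $1\leq p\leq\infty$, and for arbitrary algebra isomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

The uniform Roe algebra of a space is generated by the operators that move points a bounded distance. We are concerned with recovering the space from this algebra, and with how few hypotheses are needed to do so.

A \emph{coarse space} is a set $X$ with a family of subsets of $X\times X$, the \emph{entourages}, which contains the diagonal and is stable under subsets, finite unions, inverses and compositions. It is \emph{uniformly locally finite} (u.l.f.) if for each entourage $E$ the sections $E[x]=\{x'\mid (x,x')\in E\}$ have uniformly bounded finite cardinality. In a metric space, the entourages are the sets on which the metric is bounded. All our spaces are nonempty, and metrics may take the value $\infty$. No discreteness or countability is assumed.

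\begin{definition}
A map $f\colon X\to Y$ between coarse spaces is \emph{coarse} if $f\times f$ takes entourages to entourages. Two maps $f,f'$ are \emph{close} if $\{(f(x),f'(x))\mid x\in X\}$ is an entourage. A coarse map having a coarse inverse up to closeness is a \emph{coarse equivalence}. A \emph{bijective coarse equivalence} is a bijection $h$ such that $h$ and $h^{-1}$ are coarse.
\end{definition}

For $p\in[1,\infty]$, let $\M_p(X)$ be the Banach algebra of complex $X$-by-$X$ matrices acting boundedly on $\ell_p(X)$. The \emph{support} of a matrix is the set of positions of its nonzero entries.

\begin{definition}
The \emph{$\ell_p$ uniform Roe algebra} $\bu(X)$ of a coarse space $X$ is the norm closure of the set of elements of $\M_p(X)$ whose support is an entourage. For $p=2$ this is the \emph{uniform Roe algebra} $\cstu(X)$.
\end{definition}

A bijection $h\colon X\to Y$ has a permutation matrix $U_h$, with $U_h\delta_x=\delta_{h(x)}$. If $h$ is a bijective coarse equivalence, then $\Ad(U_h)\colon a\mapsto U_haU_h^{-1}$ maps $\bu(X)$ isometrically onto $\bu(Y)$. Rigidity is the converse.

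\begin{problem}\label{prob:main}
For which coarse spaces does an isomorphism $\bu(X)\cong\bu(Y)$ force $X$ and $Y$ to be bijectively coarsely equivalent?
\end{problem}

Consider first $^*$-isomorphisms and u.l.f.\ metric spaces. Under property A, \v Spakula and Willett \cite{SW} obtained a coarse equivalence, and White and Willett \cite{WW} a bijective one. Property A was removed from the first result by Baudier, Braga, Farah, Khukhro, Vignati and Willett \cite{BBFKVW}, and from the second by Vignati \cite{V}. Zhang \cite{Z} then removed metrizability, and so settled the case of two u.l.f.\ coarse spaces.

Less is known in two other directions. Without uniform local finiteness, Mart\'inez and Vigolo \cite{MV} showed that metric spaces with $^*$-isomorphic uniform Roe algebras are coarsely equivalent, but their theorem does not give a bijection. For $p\neq2$ and u.l.f.\ metric spaces, a Banach algebra isomorphism gives a coarse equivalence \cite[Theorem 3.8]{BBFKVW}. A bijective one was obtained by Chung and Li \cite[Theorem 1.7]{CL} when the isomorphism is isometric, and by Braga and Vignati \cite[Theorem 1.5]{BV} under property A.

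Our main result gives a bijection in all these situations.

\begin{theoremi}\label{thmi:main}
Let $p\in[1,\infty]$, and let $X$ and $Y$ be coarse spaces. Assume that
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{case:metric} both $X$ and $Y$ are metric spaces, or
\item\label{case:ulf} at least one of $X$ and $Y$ is uniformly locally finite.
\end{enumerate}
If $\bu(X)$ and $\bu(Y)$ are isomorphic as complex algebras, then $X$ and $Y$ are bijectively coarsely equivalent.
\end{theoremi}

Already for $p=2$, case \ref{case:metric} removes the only geometric hypothesis from the main theorem of \cite{V}, and case \ref{case:ulf} removes the hypothesis on one of the two spaces from that of \cite{Z}. To our knowledge, for general $p$ the theorem is new even for u.l.f.\ metric spaces. For $1<p<\infty$ it becomes false if `both' is replaced by `one of' in \ref{case:metric}, or if `uniformly' is deleted in \ref{case:ulf}; see \S\ref{ss:remarks}.

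To see what bijectivity adds in unbounded geometry, replace each $n\in\N$ by a cluster of $\lceil n^\alpha\rceil$ points at mutual distance one, where $\alpha>0$. All these spaces are coarsely equivalent to $\N$. Their balls grow like $r^{1+\alpha}$, so by Theorem~\ref{thmi:main} their uniform Roe algebras are pairwise nonisomorphic.

The proof also describes the isomorphisms. Each has the form $\Ad(uU_h)$ with $h$ a bijective coarse equivalence, where $u$ is invertible in the quasi-local algebra $\bql(Y)$ (Definition~\ref{def:ql}) in case \ref{case:metric}, and in $\bu(Y)$ in case \ref{case:ulf}. We draw two consequences.

The first concerns Cartan subalgebras. For u.l.f.\ metric spaces, uniqueness of \emph{co-separable} Cartan subalgebras isomorphic to $\ell_\infty(\N)$ was proved in \cite{WW} under property A and in \cite{V} in general. Neither co-separability nor metrizability is needed.

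\begin{theoremi}\label{thmi:cartan}
Let $X$ be a u.l.f.\ coarse space. Every Cartan subalgebra of $\cstu(X)$ which is $^*$-isomorphic to $\ell_\infty(I)$ for some set $I$ is conjugate to $\ell_\infty(X)$ by a unitary of $\cstu(X)$.
\end{theoremi}

The second extends the computation of outer automorphism groups in \cite{BVGelfand,V}. Let $\mathrm{BijCoa}(X)$ be the group of closeness classes of bijective coarse equivalences $X\to X$. For a unital algebra $\cA$, let $\mathrm{Out}(\cA)$ be its group of algebra automorphisms modulo conjugations by invertible elements.

\begin{theoremi}\label{thmi:out}
Let $p\in[1,\infty]$. The assignment $h\mapsto\Ad(U_h)$ induces an isomorphism of $\mathrm{BijCoa}(X)$ onto $\mathrm{Out}(\bu(X))$ for every u.l.f.\ coarse space $X$, and onto $\mathrm{Out}(\bql(X))$ for every metric space $X$.
\end{theoremi}

After an outline in \S\ref{ss:strategy}, we study in \S\ref{S:prelim} how isomorphisms act on diagonal operators. Theorem~\ref{thmi:main} is proved in \S\ref{S:main}. The two corollaries, the counterexample and two open questions are in \S\ref{S:cor}.

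\subsection{The strategy}\label{ss:strategy}
An isomorphism $\Phi$ is conjugation by an invertible matrix $T$, whose inverse we call $S$. After transposing, we may assume $p\geq2$. Both parts of the proof average over the group of diagonal sign matrices $z$, after a Baire category argument in the style of Braga and Farah \cite[Lemma 4.9]{BF} has made the estimates on $\Phi(z)$ uniform in $z$. Lorentz and Willett \cite{LW} used this combination to study derivations.

In case \ref{case:metric} we follow \cite{WW,V} in deriving Hall's condition from a norm estimate. We also use the key idea of \cite{V}, that slowly varying functions are sent close to the diagonal. There this is deduced from the centre of the uniform Roe corona, using local finiteness. Here it follows from averaging a commutator estimate. Two further obstacles arise. The columns of $T$ need not have large entries, so we show instead that each is concentrated on a ball of fixed radius. This is an $\ell_p$ relative of the concentration inequality of \cite{MV}. Moreover, Hall's theorem fails for families of infinite sets, and we replace it by a version which allows a bounded error.

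In case \ref{case:ulf} large entries do exist, by an $\ell_p$ version of Zhang's moment argument \cite[\S4]{Z}. They give a sparse matrix $V$ such that the diagonal of $VT$ is a projection $\chi_{X_0}$. The central point is the identity
\[
\chi_{X_0}S=\int zV\Phi(z)\,dz,
\]
which transfers approximation properties from the operators $\Phi(z)$ to the implementing matrix itself. It needs no adjoints or polar decompositions, and it lets us prove that the second space is u.l.f. As in \cite{Z}, we then use $\ell_1$-paving to work with finitely many entourages at a time, and we find the bijection inside the support of an invertible matrix.

\section{Diagonal operators and their images}\label{S:prelim}

Fix $p\in[1,\infty]$, with conjugate exponent $p'$. Let $\M_p(Y,X)$ be the space of $Y$-by-$X$ matrices $a$ for which the supremum $\norm a$ of the $\ell_p$ operator norms of finite submatrices is finite, so that $\M_p(X)=\M_p(X,X)$. These are the bounded operators $\ell_p(X)\to\ell_p(Y)$ if $p<\infty$, and the weak$^*$-continuous ones if $p=\infty$. Columns of $a$ have $\ell_p$-norm at most $\norm a$, and rows have $\ell_{p'}$-norm at most $\norm a$. Transposition is an isometry onto $\M_{p'}(X,Y)$ and reverses products. For the topology of entrywise convergence, the norm is lower semicontinuous and closed balls are compact.

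We identify $\ell_\infty(X)$ with the diagonal matrices. We write $\chi_A$ for the indicator function of $A$, $e_{xx'}$ for the matrix unit taking $\delta_{x'}$ to $\delta_x$, and $\delta_x^*$ for evaluation at $x$. The operator $\xi\otimes\varphi$ maps $\eta$ to $\varphi(\eta)\xi$.

Two points of a coarse space lie in the same \emph{component} if the pair belongs to an entourage. A closed subalgebra of $\M_p(X)$ is \emph{admissible} if it contains $\bu(X)$ and its elements are block diagonal with respect to the components. The first lemma is a variant of a standard fact; compare \cite{SW,BV,Z}.

\begin{lemma}\label{lem:spatial}
Let $\Phi\colon\cA\to\cB$ be an algebra isomorphism between admissible subalgebras of $\M_p(X)$ and $\M_p(Y)$. Then there is $T\in\M_p(Y,X)$, with inverse $S\in\M_p(X,Y)$, such that $\Phi(a)=TaS$ for all $a\in\cA$.
\end{lemma}

\begin{proof}
By transposition we may assume $p<\infty$. If $C$ is a component of $X$, $x\in C$ and $\xi\in\ell_p(C)$, then $\xi\otimes\delta_x^*\in\cA$. So $\cA$ acts algebraically irreducibly on each $\ell_p(C)$, and is therefore semisimple. The same holds for $\cB$. By Johnson's theorem \cite{J}, a homomorphism from a Banach algebra onto a semisimple Banach algebra is continuous. Hence $\Phi$ and $\Phi^{-1}$ are bounded.

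Fix a component $C$ and $x\in C$, and let $e=\Phi(e_{xx})$. This is a nonzero idempotent with $e\cB e=\mathbb Ce$. Choose a position $(y',y)$ where $e$ has a nonzero entry. Then $y$ and $y'$ lie in one component $D(C)$, and $e\,e_{yy'}\,e$ has rank one. Thus $e=\eta\otimes\varphi$, where $\eta\in\ell_p(D(C))$ is a unit vector and $1\leq\norm\varphi\leq\norm\Phi$. Now $\Phi$ maps the left ideal
\[
\cA e_{xx}=\{\xi\otimes\delta_x^*\mid\xi\in\ell_p(C)\}\quad\text{onto}\quad\cB e=\{\zeta\otimes\varphi\mid\zeta\in\ell_p(D(C))\}.
\]
So $\Phi(\xi\otimes\delta_x^*)=T_C\xi\otimes\varphi$ defines a linear bijection $T_C\colon\ell_p(C)\to\ell_p(D(C))$. It satisfies $\norm{T_C}\leq\norm\Phi$, $\norm{T_C^{-1}}\leq\norm\Phi\norm{\Phi^{-1}}$ and $\Phi(a)T_C\xi=T_Ca\xi$.

The map $C\mapsto D(C)$ is injective, because $\Phi(\chi_C)$ is the identity on $\ell_p(D(C))$ and vanishes on $\ell_p(D(C'))$ for $C'\neq C$. It is surjective, because if it missed $D$ then $\Phi^{-1}(\chi_D)$ would vanish on every $\ell_p(C)$. Take $T=\bigoplus_CT_C$.
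\end{proof}

Whenever $\Phi\colon\cA\to\cB$ is as in Lemma~\ref{lem:spatial}, we keep the notation $T$, $S$ and put $K=\max\{\norm T,\norm S\}\geq1$. In particular, all columns of $T$ and $S$ have norm between $1/K$ and $K$.

\begin{definition}\label{def:ql}
Subsets $A,B$ of a metric space $Y$ are \emph{$s$-separated} if $d(y,y')>s$ for all $y\in A$ and $y'\in B$. For $b\in\M_p(Y)$ let
\[
q_s(b)=\sup\{\norm{\chi_Ab\chi_B}\mid A,B\text{ are $s$-separated}\}.
\]
The \emph{quasi-local algebra} is $\bql(Y)=\{b\in\M_p(Y)\mid\lim_{s\to\infty}q_s(b)=0\}$.
\end{definition}

We write $B_r(y)$ for the closed ball and $B_r(A)=\bigcup_{y\in A}B_r(y)$. Inserting $\chi_{B_t(B)}$ and its complement in the middle of $\chi_Aab\chi_B$ gives
\begin{equation}\label{eq:product}
q_{s+t}(ab)\leq q_s(a)\norm b+\norm a\,q_t(b).
\end{equation}
It follows that $\bql(Y)$ is an admissible algebra.

For u.l.f.\ coarse spaces we use a different measure of locality. Let $\Sp_k$ be the set of matrices with at most $k$ nonzero entries in each row and each column, all of modulus at most $k$. Let $\sigma_k(b)$ be the distance from $b$ to $\Sp_k$. If $Y$ is u.l.f., then $\sigma_k(b)\to0$ for all $b\in\bu(Y)$.

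Call a decreasing sequence of functions $\rho_k\colon\M_p(Y)\to[0,\infty)$ a \emph{gauge} if each $\rho_k$ is entrywise lower semicontinuous and
\[
\rho_{k+l}(a+b)\leq\rho_k(a)+\rho_l(b),\qquad\rho_k(\lambda a)\leq\rho_k(a)\quad\text{for }|\lambda|\leq1.
\]
Both $(q_k)$ and $(\sigma_k)$ are gauges. For the latter, semicontinuity holds because $\Sp_k$ is entrywise compact.

\begin{lemma}\label{lem:baire}
Let $\Phi\colon\cA\to\cB$ be as in Lemma~\ref{lem:spatial}, and let $(\rho_k)$ be a gauge with $\rho_k(b)\to0$ for all $b\in\cB$. Then for each $a\in\cA$ we have $\rho_k(\Phi(za))\to0$ uniformly for $z$ in the unit ball of $\ell_\infty(X)$.
\end{lemma}

\begin{proof}
The unit ball $Z$ is a compact Hausdorff space under pointwise convergence. The $(y,y')$ entry of $\Phi(za)$ is $\sum_xT_{yx}z(x)(aS)_{xy'}$, and by H\"older's inequality the coefficients are absolutely summable. So $z\mapsto\Phi(za)$ is entrywise continuous on $Z$.

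Given $\varepsilon>0$, the closed sets $Z_k=\{z\in Z\mid\rho_k(\Phi(za))\leq\varepsilon\}$ cover $Z$, and by Baire's theorem one of them has interior. Hence there are $k$, a finite set $J\subseteq X$, and $w\in Z$ supported in $J$, such that $w+\chi_{X\setminus J}z\in Z_k$ for all $z\in Z$. Writing $z=(w+\chi_{X\setminus J}z)-w+\sum_{j\in J}z(j)e_{jj}$, we get
\[
\rho_{2k+l|J|}(\Phi(za))\leq2\varepsilon+\sum_{j\in J}\rho_l(\Phi(e_{jj}a)).
\]
The right side does not depend on $z$, and is at most $3\varepsilon$ for large $l$.
\end{proof}

Let $\Sigma_X=\{-1,1\}^X\subseteq\ell_\infty(X)$, with Haar probability measure $dz$. Bounded, entrywise continuous matrix valued functions on $\Sigma_X$ are integrated entrywise. The integral lies in every entrywise compact convex set containing the range of the function. The diagonal part of $a\in\M_p(X)$ is $\E_X(a)=\int zaz\,dz$, and therefore
\begin{equation}\label{eq:average}
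\norm{a-\E_X(a)}\leq\sup_{z\in\Sigma_X}\norm{[a,z]}.
\end{equation}

Let $\Sum_C$ be the set of matrices all of whose rows and columns have $\ell_1$-norm at most $C$. It is convex and entrywise compact, its elements have norm at most $C$ by Schur's test, and $\Sp_k\subseteq\Sum_{k^2}$. Call a matrix \emph{almost summable} if it is a norm limit of elements of $\bigcup_C\Sum_C$. Products of almost summable matrices are almost summable. The next lemma is a known paving argument (see \cite{BHKW} and \cite[\S5]{Z}).

\begin{lemma}\label{lem:paving}
If $a\in\M_p(X)$ is almost summable, then $\E_X(a)$ is a norm limit of finite convex combinations of the matrices $zaz$, $z\in\Sigma_X$.
\end{lemma}

\begin{proof}
We may assume $a\in\Sum_C$. For each $m$ there is a colouring $c\colon X\to\{1,\dots,m\}$ with
\[
\sum_{x'\neq x,\ c(x')=c(x)}(|a_{xx'}|+|a_{x'x}|)\leq 2C/m\qquad\text{for all }x.
\]
Indeed, if $X$ is finite, take a colouring minimising the total weight of monochromatic pairs. If the inequality failed at $x$, recolouring $x$ would lower that weight. The general case follows by compactness of $\{1,\dots,m\}^X$. The average of $zaz$ over the finitely many $z\in\Sigma_X$ that are constant on colour classes differs from $\E_X(a)$ by an element of $\Sum_{2C/m}$.
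\end{proof}

We end the section with the estimates needed for metric spaces. Part \ref{u3} is our substitute for the results on slowly oscillating functions in \cite[\S2]{V}. Its proof uses the slicing argument familiar from \cite{ST}.

\begin{prop}\label{prop:uniform}
Let $X$ and $Y$ be metric spaces, and let $\Phi\colon\cA\to\cB$ be as in Lemma~\ref{lem:spatial}, with $\cB\subseteq\bql(Y)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{u1} As $s\to\infty$, $q_s(\Phi(z))\to0$ uniformly for $z$ in the unit ball of $\ell_\infty(X)$.
\item\label{u2} For each $r>0$, as $s\to\infty$, $q_s(\Phi(e_{xx'}))\to0$ uniformly over all $x,x'$ with $d(x,x')\leq r$.
\item\label{u3} As $R\to\infty$, $\norm{S\psi T-\E_X(S\psi T)}\to0$ uniformly over all $\frac1R$-Lipschitz functions $\psi\colon Y\to[0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}
Part \ref{u1} is Lemma~\ref{lem:baire} with $a=1$.

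For \ref{u2}, fix $\varepsilon>0$. There are $s$ and a finite $J\subseteq X$ such that $q_s(\Phi(e_{xx'}))\leq\varepsilon$ whenever $x,x'\notin J$ and $d(x,x')\leq2r$. Otherwise we could choose pairwise disjoint sets $\{x_n,x_n'\}$ with $d(x_n,x_n')\leq2r$ and $q_n(\Phi(e_{x_nx_n'}))>\varepsilon$, and this would contradict Lemma~\ref{lem:baire} for the matrix $a=\sum_ne_{x_nx_n'}$.

For each $j\in J$ with $B_r(j)\not\subseteq J$, choose $j^*\in B_r(j)\setminus J$. Enlarge $s$ so that $q_s(\Phi(e_{xx'}))\leq\varepsilon$ also holds for the finitely many pairs at distance at most $r$ taken from $J$ and the points $j^*$. The only pairs left consist of some $j\in J$ and some $x\in B_r(j)\setminus J$. For these, $d(x,j^*)\leq 2r$ and
\[
e_{xj}=e_{xj^*}e_{j^*j},\qquad e_{jx}=e_{jj^*}e_{j^*x}.
\]
By \eqref{eq:product}, both $q_{2s}(\Phi(e_{xj}))$ and $q_{2s}(\Phi(e_{jx}))$ are at most $2K^2\varepsilon$.

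For \ref{u3}, let $n\geq1$, $s>0$, $R\geq ns$ and $b\in\M_p(Y)$. Put $A_i=\psi^{-1}([\frac in,\frac{i+1}n))$ for $0\leq i\leq n$, and $\psi'=\sum_i\frac in\chi_{A_i}$. Then $\norm{\psi-\psi'}\leq1/n$ and
\[
[\psi',b]=\sum_{i,j}\tfrac{i-j}n\,\chi_{A_i}b\chi_{A_j}.
\]
The terms with $i-j=1$ occupy disjoint rows and disjoint columns, so their sum has norm at most $\norm b/n$. The same holds for $i-j=-1$. If $|i-j|\geq2$, then $A_i$ and $A_j$ are $s$-separated. Hence
\[
\norm{[\psi,b]}\leq4\norm b/n+(n+1)^2q_s(b).
\]
Since $[S\psi T,z]=S[\psi,\Phi(z)]T$, inequality \eqref{eq:average} gives
\[
\norm{S\psi T-\E_X(S\psi T)}\leq\frac{4K^4}n+K^2(n+1)^2\sup_{z\in\Sigma_X}q_s(\Phi(z)).
\]
Choose first $n$ and then, by \ref{u1}, $s$ so that the right side is small.
\end{proof}

\section{The main result}\label{S:main}

Theorem~\ref{thmi:main} follows from the next two statements. In case \ref{case:ulf} one exchanges the two spaces if necessary.

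\begin{theorem}\label{thm:metric}
Let $X$ and $Y$ be metric spaces, and let $\Phi\colon\cA\to\cB$ be an algebra isomorphism between closed algebras with
\[
\bu(X)\subseteq\cA\subseteq\bql(X)\quad\text{and}\quad\bu(Y)\subseteq\cB\subseteq\bql(Y).
\]
Then $\Phi=\Ad(uU_h)$ for a bijective coarse equivalence $h\colon X\to Y$ and an invertible element $u$ of $\bql(Y)$.
\end{theorem}

\begin{theorem}\label{thm:ulf}
Let $X$ be any coarse space, $Y$ a u.l.f.\ coarse space, and $\Phi\colon\bu(X)\to\bu(Y)$ an algebra isomorphism. Then $\Phi=\Ad(uU_h)$ for a bijective coarse equivalence $h\colon X\to Y$ and an invertible element $u$ of $\bu(Y)$. If $p=2$ and $\Phi$ is a $^*$-isomorphism, $u$ can be chosen unitary.
\end{theorem}

Replacing $\Phi$ by $a\mapsto\Phi(a^t)^t$ changes $p$ to $p'$ and $\Ad(uU_h)$ to $\Ad((u^t)^{-1}U_h)$. \emph{We therefore assume throughout this section that $2\leq p\leq\infty$.} In particular, the rows of $T$ and $S$ have $\ell_2$-norm at most $K$.

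We use two classical facts. Hall's theorem \cite{H} says that an arbitrary family $(F_i)_{i\in I}$ of \emph{finite} sets has an injective choice function if $|A|\leq|\bigcup_{i\in A}F_i|$ for all finite $A\subseteq I$. The Cantor--Schr\"oder--Bernstein construction turns injections $f\colon X\to Y$ and $g\colon Y\to X$ into a bijection $h\colon X\to Y$ such that, for each $x$, either $h(x)=f(x)$ or $g(h(x))=x$.

\subsection{Metric spaces}
Fix $\Phi$ as in Theorem~\ref{thm:metric}. Proposition~\ref{prop:uniform} applies to both $\Phi$ and $\Phi^{-1}$. For $\xi\in\ell_p(Y)$ put
\[
\tau(\xi;y,r)=\norm{\chi_{Y\setminus B_r(y)}\xi},
\]
and use the same notation on $X$. Splitting $\xi$ along $B_r(y)$ gives
\begin{equation}\label{eq:tail}
\tau(b\xi;y,r+t)\leq q_t(b)\norm\xi+\norm b\,\tau(\xi;y,r).
\end{equation}
Put $\varepsilon_0=1/(3K)$. If $\xi$ is a column of $T$ or $S$, then
\begin{equation}\label{eq:centres}
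\tau(\xi;y,r)\leq\varepsilon_0\ \text{ and }\ \tau(\xi;y',r')\leq\varepsilon_0\quad\text{imply}\quad d(y,y')\leq r+r',
\end{equation}
since disjointness of the two balls would give $\norm\xi\leq2\varepsilon_0<1/K$.

\begin{lemma}\label{lem:concentration}
There are coarse maps $f\colon X\to Y$ and $g\colon Y\to X$, inverse to each other up to closeness, such that
\[
\lim_{r\to\infty}\sup_x\tau(T\delta_x;f(x),r)=0\quad\text{and}\quad\lim_{r\to\infty}\sup_y\tau(S\delta_y;g(y),r)=0.
\]
\end{lemma}

\begin{proof}
Say that $x$ and $y$ are \emph{$(\varepsilon,r)$-paired} if $\tau(T\delta_x;y,r)\leq\varepsilon$ and $\tau(S\delta_y;x,r)\leq\varepsilon$.

\begin{claim}
For each $\varepsilon>0$ there is $r$ such that every point of either space is $(\varepsilon,r)$-paired with some point of the other.
\end{claim}

\begin{proof}
Since $p\geq2$, any finitely many vectors $v_i\in\ell_p(Y)$ satisfy
\begin{equation}\label{eq:cotype}
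\norm{(\norm{v_i})_i}_p\leq\max_{\pm}\Big\|\sum_i\pm v_i\Big\|.
\end{equation}
For $p=\infty$ this follows from convexity of the norm. For $p<\infty$, the mean of $|\sum_i\pm v_i(y)|^p$ over all signs is at least $(\sum_i|v_i(y)|^2)^{p/2}\geq\sum_i|v_i(y)|^p$, and we sum over $y$.

Let $0<\eta\leq1/(4K^2)$ satisfy $5K^3\eta\leq\varepsilon$. Choose $s$ so that $q_s\leq\eta$ on the images of all diagonal contractions under $\Phi$ and $\Phi^{-1}$. For finitely supported $z$ we have
\[
\chi_{Y\setminus B_s(y)}\Phi(z)\delta_y=\sum_xz(x)S_{xy}\,\chi_{Y\setminus B_s(y)}T\delta_x.
\]
So \eqref{eq:cotype} gives the first of the following inequalities, and the second is symmetric:
\begin{align}
\norm{\big(S_{xy}\,\tau(T\delta_x;y,s)\big)_{x\in X}}_p&\leq\eta\quad\text{for all }y\in Y,\label{eq:c1}\\
\norm{\big(T_{yx}\,\tau(S\delta_y;x,s)\big)_{y\in Y}}_p&\leq\eta\quad\text{for all }x\in X.\label{eq:c2}
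\end{align}
By Proposition~\ref{prop:uniform}\ref{u2}, choose $t$ with $q_t(\Phi(e_{xx'}))\leq\eta$ whenever $d(x,x')\leq s$.

Fix $x\in X$. As $\norm{T\delta_x}\geq1/K$, \eqref{eq:c2} provides $y$ with
\[
\tau(S\delta_y;x,s)\leq2K\eta\leq1/(2K).
\]
Then $\norm{\chi_{B_s(x)}S\delta_y}\geq1/(2K)$, so \eqref{eq:c1} provides $x'\in B_s(x)$ with $\tau(T\delta_{x'};y,s)\leq4K\eta$. Since $T\delta_x=\Phi(e_{xx'})T\delta_{x'}$, inequality \eqref{eq:tail} gives
\[
\tau(T\delta_x;y,s+t)\leq K\eta+4K^3\eta\leq\varepsilon.
\]
Thus $x$ and $y$ are $(\varepsilon,s+t)$-paired. Points of $Y$ are treated symmetrically.
\end{proof}

Let $r_0$ be given by the claim for $\varepsilon_0$. Choose $f(x)$ to be $(\varepsilon_0,r_0)$-paired with $x$, and $g(y)$ to be $(\varepsilon_0,r_0)$-paired with $y$. Applying \eqref{eq:centres} to $S\delta_{f(x)}$ gives $d(g(f(x)),x)\leq2r_0$. Likewise $d(f(g(y)),y)\leq2r_0$.

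If $\varepsilon\leq\varepsilon_0$ and $y$ is $(\varepsilon,r)$-paired with $x$, then $d(y,f(x))\leq r+r_0$ by \eqref{eq:centres}. Hence $\tau(T\delta_x;f(x),2r+r_0)\leq\varepsilon$. This proves the first limit, and the second is symmetric.

Finally, fix $r>0$. By the first limit, Proposition~\ref{prop:uniform}\ref{u2} and \eqref{eq:tail}, there is $R$ such that whenever $d(x,x')\leq r$ we have
\[
\tau(T\delta_x;f(x'),R)=\tau(\Phi(e_{xx'})T\delta_{x'};f(x'),R)\leq\varepsilon_0.
\]
Then $d(f(x),f(x'))\leq R+r_0$ by \eqref{eq:centres}. So $f$ is coarse, and by symmetry so is $g$.
\end{proof}

Fix these maps $f$ and $g$. We now pass from single columns to arbitrary sets of columns.

\begin{lemma}\label{lem:estimate}
As $R\to\infty$,
\[
\sup_{A\subseteq X}\norm{\chi_{Y\setminus B_R(f(A))}T\chi_A}\to0\quad\text{and}\quad\sup_{B\subseteq Y}\norm{\chi_{X\setminus B_R(g(B))}S\chi_B}\to0.
\]
\end{lemma}

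\begin{proof}
Let $\psi\colon Y\to[0,1]$ be $\frac1R$-Lipschitz. The number $(S\psi T)_{xx}-\psi(f(x))$ is the $x$-coordinate of $S(\psi-\psi(f(x)))T\delta_x$. So, for every $r$, its modulus is at most
\[
K^2r/R+K\tau(T\delta_x;f(x),r).
\]
Taking $r=\sqrt R$, Lemma~\ref{lem:concentration} and Proposition~\ref{prop:uniform}\ref{u3} show that
\[
\norm{S\psi T-\psi\circ f}\to0\quad\text{as }R\to\infty,\text{ uniformly in }\psi.
\]
Given a nonempty $A\subseteq X$, take $\psi=\min\{1,d(\cdot,f(A))/R\}$. Then $\psi=1$ off $B_R(f(A))$ and $\psi\circ f=0$ on $A$. Therefore
\[
\chi_{Y\setminus B_R(f(A))}T\chi_A=\chi_{Y\setminus B_R(f(A))}T\,(S\psi T-\psi\circ f)\,\chi_A.
\]
This gives the first limit, and the second is symmetric.
\end{proof}

Balls may be infinite, so Hall's theorem does not apply to them directly. The following purely combinatorial lemma takes its place.

\begin{lemma}\label{lem:marriage}
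Let $\varphi$ be a map with countable fibres from a set $X$ to a metric space $Y$. Suppose $R>0$ satisfies $|A|\leq|B_R(\varphi(A))|$ for all finite $A\subseteq X$. Then there is an injection $\varphi'\colon X\to Y$ with $d(\varphi(x),\varphi'(x))\leq5R$ for all $x$.
\end{lemma}

\begin{proof}
Let $Y_\infty$ be the set of $y$ for which $B_R(y)$ is infinite. By Zorn's lemma, take a maximal family $(Z_i)$ of pairwise disjoint, countably infinite subsets of $Y$ of diameter at most $2R$. Let $Z$ be its union. By maximality, $B_R(y)\setminus Z$ is finite for every $y\in Y$.

Each $y\in Y_\infty\setminus Z$ is thus within $R$ of a point of some $Z_i$, and we attach it to one such $Z_i$. The points attached to $Z_i$ lie in the countable set $\bigcup_{y'\in Z_i}(B_R(y')\setminus Z)$. We obtain pairwise disjoint, countably infinite sets $Z_i'$ of diameter at most $4R$, whose union $Z'$ contains $Y_\infty$.

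On $X\setminus\varphi^{-1}(Y_\infty)$, Hall's theorem gives an injection $\varphi_0$ with $\varphi_0(x)\in B_R(\varphi(x))$. Extend it by $\varphi_0=\varphi$ on $\varphi^{-1}(Y_\infty)$. Then $\varphi_0$ has countable fibres and is injective on $\varphi_0^{-1}(Y\setminus Z')$. To obtain $\varphi'$, replace $\varphi_0$ on each countable set $\varphi_0^{-1}(Z_i')$ by an injection into $Z_i'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Choose $R$ so that both suprema in Lemma~\ref{lem:estimate} are at most $1/(2K)$. For $A\subseteq X$ and $\xi\in\ell_p(A)$ we then have
\[
\norm{\chi_{B_R(f(A))}T\xi}\geq\norm\xi/(2K).
\]
Comparing dimensions, $|A|\leq|B_R(f(A))|$ for finite $A$. Taking $A=\{x\}$, we can choose $\varphi(x)\in B_R(f(x))$ with $T_{\varphi(x),x}\neq0$. Rows of $T$ have countable support, so $\varphi$ has countable fibres. Also $B_R(f(A))\subseteq B_{2R}(\varphi(A))$. By Lemma~\ref{lem:marriage}, $f$ is close to an injection $f'$. Symmetrically, $g$ is close to an injection $g'$.

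Let $h$ be the bijection obtained from $f'$ and $g'$. For each $x$, either $h(x)=f'(x)$ or $f(x)=f(g'(h(x)))$. Since $f\circ g'$ is close to the identity, $h$ is close to $f$. Hence $g\circ h$ is close to the identity, and so $h^{-1}$ is close to $g$. Thus $h$ and $h^{-1}$ are coarse.

Put $u=TU_h^{-1}$, so that $\Phi=\Ad(uU_h)$ and $u^{-1}=U_hS$. For $A,B\subseteq Y$,
\[
\norm{\chi_Au\chi_B}=\norm{\chi_AT\chi_{h^{-1}(B)}}\quad\text{and}\quad\norm{\chi_Au^{-1}\chi_B}=\norm{\chi_{h^{-1}(A)}S\chi_B}.
\]
For every $r$ there is $s$ such that, for all $B$, the set $B_s(B)$ contains both $B_r(f(h^{-1}(B)))$ and $h(B_r(g(B)))$. So Lemma~\ref{lem:estimate} shows that $u$ and $u^{-1}$ are quasi-local.
\end{proof}

\subsection{One uniformly locally finite space}
Now fix $\Phi$ as in Theorem~\ref{thm:ulf}; the letters $f$ and $g$ will denote new maps. Since $Y$ is u.l.f., Lemma~\ref{lem:baire} applies to the gauge $(\sigma_k)$. In particular,
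\begin{equation}\label{eq:sparse}
\lim_{k\to\infty}\ \sup_{z\in\Sigma_X}\sigma_k(\Phi(z))=0.
\end{equation}

\begin{lemma}\label{lem:entries}
There is $\gamma>0$ such that for each $y\in Y$ there are $x\in X$ and $y'\in Y$ with $|S_{xy}|\geq\gamma$ and $|T_{y'x}|\geq\gamma$.
\end{lemma}

\begin{proof}
If $p=\infty$, every column of $S$ and of $T$ has an entry of modulus at least $1/(2K)$. So let $p<\infty$. Choose $k$ with $\sigma_k(\Phi(z))<1/(2K^2)$ for all $z\in\Sigma_X$.

Fix $y$ and put $v_z=\Phi(z)\delta_y$. Then $K^{-2}\leq\norm{v_z}\leq K^2$, and $v_z$ is within $1/(2K^2)$ of a vector with at most $k$ nonzero coordinates. Hence some coordinate of $v_z$ has modulus at least $c=1/(2kK^2)$.

We have $v_z(y')=\sum_xz(x)T_{y'x}S_{xy}$, and all the $v_z$ are supported in one countable set. Put $\beta(y')=(\sum_x|T_{y'x}S_{xy}|^2)^{1/2}$. By Jensen's inequality and Khintchine's inequality, there is a constant $C_p$ depending only on $p$ such that
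\[
\beta(y')^p\leq\int|v_z(y')|^p\,dz\quad\text{and}\quad\int|v_z(y')|^{2p}\,dz\leq C_p\,\beta(y')^{2p}.
\]
Summing over $y'$, we obtain $\sum_{y'}\beta(y')^p\leq K^{2p}$ and
\[
c^{2p}\leq C_p\sum_{y'}\beta(y')^{2p}\leq C_pK^{2p}\sup_{y'}\beta(y')^p.
\]
On the other hand, H\"older's inequality gives $\sum_x|T_{y'x}S_{xy}|\leq K^2$, and so
\[
\beta(y')^2\leq K^2\sup_x|T_{y'x}S_{xy}|.
\]
Thus $\sup_{x,y'}|T_{y'x}S_{xy}|$ has a positive lower bound independent of $y$. Both factors have modulus at most $K$, and the lemma follows.
\end{proof}

Use the lemma to choose $g\colon Y\to X$ and, with $X_0=g(Y)$, a map $f\colon X_0\to Y$ such that
\[
|S_{g(y),y}|\geq\gamma\quad(y\in Y),\qquad|T_{f(x),x}|\geq\gamma\quad(x\in X_0).
\]
By the $\ell_2$ bound on rows, the fibres of $f$ and $g$ have at most $N=(K/\gamma)^2$ points. Define an $X$-by-$Y$ matrix $V$ and a $Y$-by-$X$ matrix $W$ by
\[
V_{x,f(x)}=1/T_{f(x),x}\quad(x\in X_0),\qquad W_{y,g(y)}=1/S_{g(y),y}\quad(y\in Y),
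\]
all other entries being zero. Both belong to some $\Sp_k$, and
\[
\E_X(VT)=\chi_{X_0},\qquad\E_Y(WS)=1,\qquad W=W\chi_{X_0}.
\]
For an entourage $E$ of $X$, put $\Gamma(E)=\{(y,x)\mid(g(y),x)\in E\}$.

\begin{lemma}\label{lem:approx}
The matrix $\chi_{X_0}S$ is almost summable. Moreover, $T$ is a norm limit of matrices each of which is supported in $\Gamma(E)$ for some entourage $E$.
\end{lemma}

\begin{proof}
The $(x,y)$ entry of $zV\Phi(z)=zVTzS$ is the absolutely convergent sum $\sum_{x'}z(x)z(x')(VT)_{xx'}S_{x'y}$. Its integral over $\Sigma_X$ is $(VT)_{xx}S_{xy}$. That is,
\[
\chi_{X_0}S=\int zV\Phi(z)\,dz.
\]
Let $\varepsilon>0$. By \eqref{eq:sparse}, there is $C$ such that every $zV\Phi(z)$ lies in $\Sum_C+\{b\mid\norm b\leq\varepsilon\}$. This set is convex and entrywise compact, so it contains $\chi_{X_0}S$. This proves the first assertion.

Consequently $WS=W\chi_{X_0}S$ is almost summable. By Lemma~\ref{lem:paving}, the identity is a norm limit of finite convex combinations of the matrices $wWSw$, with $w\in\Sigma_Y$. Multiplying on the right by $T$, we see that $T$ is a norm limit of finite convex combinations of the matrices $wW\Phi^{-1}(w)$. In any one such combination, the finitely many elements $\Phi^{-1}(w)\in\bu(X)$ can be approximated by matrices supported in a common entourage $E$. The resulting combination is supported in $\Gamma(E)$.
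\end{proof}

Invertibility is an open condition. So we may fix an entourage $E_0$ and an invertible $T_0\in\M_p(Y,X)$ supported in $\Gamma(E_0)$.

\begin{lemma}\label{lem:Xulf}
The space $X$ is u.l.f.
\end{lemma}

\begin{proof}
We first show that $\sup_x|X_0\cap E[x]|<\infty$ for every entourage $E$. If not, there are pairwise disjoint sets $A_n\subseteq X_0$ with $|A_n|=n$, each contained in a section of $E$. Choose $y_n$ with $x_n=g(y_n)\in A_n$, and put
\[
\xi_n=n^{-1/p}\chi_{A_n}\in\ell_p(X),\qquad a_n=\xi_n\otimes\delta_{x_n}^*.
\]
The block diagonal matrix $a=\sum_na_n$ has norm one and is supported in $E^{-1}\circ E$. Since $a_n=\chi_{A_n}a$, Lemma~\ref{lem:baire} gives $\sup_n\sigma_k(\Phi(a_n))\to0$ as $k\to\infty$.

Now $a_nS=(\chi_{X_0}S)\Phi(a_n)$, and the first factor is almost summable. So there is $C$, independent of $n$, such that $a_nS$ is within $\gamma/2$ of an element of $\Sum_C$. In particular, its column $a_nS\delta_{y_n}=S_{x_ny_n}\xi_n$ is within $\gamma/2$ of a vector of $\ell_1$-norm at most $C$. Pairing with the unit vector $n^{-1/p'}\chi_{A_n}$ of $\ell_{p'}(X)$ gives
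\[
\gamma\leq|S_{x_ny_n}|\leq\gamma/2+Cn^{-1/p'}.
\]
As $p'\leq2$, this is false for large $n$.

Next let $E$ be an entourage, $x\in X$, and $A$ a finite subset of $E[x]$. The columns of $T_0$ indexed by $A$ are linearly independent, and they are supported in $g^{-1}\big((E\circ E_0^{-1})[x]\big)$. Hence
\[
|A|\leq N\,\big|X_0\cap(E\circ E_0^{-1})[x]\big|.
\]
By the first part, the right side is bounded independently of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ulf}]
By Lemma~\ref{lem:Xulf}, each row and each column of $T_0$ has finite support. The rows are linearly independent, and so are the columns. Thus both families of supports satisfy Hall's condition. Hall's theorem and the Cantor--Schr\"oder--Bernstein construction give a bijection $h'\colon Y\to X$ with $(T_0)_{y,h'(y)}\neq0$, and hence $(g(y),h'(y))\in E_0$, for all $y$.

If $b$ is supported in $\Gamma(E)$, then $U_{h'}b$ is supported in $E_0^{-1}\circ E$. By Lemma~\ref{lem:approx}, $U_{h'}T\in\bu(X)$, and so
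\[
TU_{h'}=\Phi(U_{h'}T)\in\bu(Y).
\]
Since $X$ is u.l.f., the whole argument also applies to $\Phi^{-1}$. It gives a bijection $h\colon X\to Y$ with $U_hS\in\bu(Y)$.

If a matrix with entries in $\{0,1\}$ lies in an $\ell_p$ uniform Roe algebra, its support is an entourage, because it is contained in the support of any matrix at distance less than one. Apply this to $U_{h\circ h'}=(U_hS)(TU_{h'})\in\bu(Y)$. It follows that $U_{h\circ h'}^{-1}\in\bu(Y)$. Therefore both
\[
u=TU_h^{-1}=(TU_{h'})U_{h\circ h'}^{-1}\quad\text{and}\quad u^{-1}=U_hS
\]
belong to $\bu(Y)$, and $\Phi=\Ad(uU_h)$.

In particular, $\Ad(U_h)$ maps $\bu(X)$ onto $\bu(Y)$. If $E$ is an entourage of $X$, its indicator matrix belongs to $\bu(X)$, since $X$ is u.l.f. Its image is the indicator matrix of $(h\times h)(E)$, which is therefore an entourage. So $h$ is coarse, and by the same reasoning so is $h^{-1}$.

Finally, suppose $p=2$ and $\Phi$ preserves adjoints. Then $\Ad(u)$ is a $^*$-automorphism of $\cstu(Y)$, so $u^*u$ is central. We may then replace $u$ by the unitary $u(u^*u)^{-1/2}$.
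\end{proof}

\section{Corollaries and concluding remarks}\label{S:cor}

\subsection{Cartan subalgebras}
A maximal abelian $^*$-subalgebra $D$ of a unital $\mathrm C^*$-algebra $\cB$ is \emph{Cartan} if it is the range of a faithful conditional expectation and $\cB$ is generated by the \emph{normalisers} of $D$. These are the elements $n$ with $nDn^*\cup n^*Dn\subseteq D$.

The proof below recalls the construction of a coarse structure from a Cartan subalgebra, due to White and Willett \cite{WW}. In their work, co-separability serves to make this structure metrizable, which Theorem~\ref{thm:ulf} does not require. For metric $X$ it follows that co-separability is automatic, as asked in \cite[\S4.1]{V}. That particular consequence can also be obtained by combining \cite{WW} with \cite{Z}.

\begin{proof}[Proof of Theorem~\ref{thmi:cartan}]
Let $D\cong\ell_\infty(I)$ be the Cartan subalgebra, with expectation $P$ and minimal projections $(p_i)_{i\in I}$. The corner $p_i\cstu(X)p_i$ commutes with $D$, so it equals $\mathbb Cp_i$. As in Lemma~\ref{lem:spatial}, $p_i$ has rank one and lives in a single component of $X$.

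If the strong sum of the $p_i$ were not $1$, there would be a rank one projection $e$, living in a single component, orthogonal to all of them. Then $e\in\cstu(X)$ and $P(e)p_i=P(ep_i)=0$ for all $i$. So $P(e)=0$, contradicting faithfulness. Hence there is a unitary $U\colon\ell_2(I)\to\ell_2(X)$ with $U\ell_\infty(I)U^*=D$.

Put $\cA=U^*\cstu(X)U$. Consider the partial permutation matrices that belong to $\cA$, and declare the finite unions of their supports to be the entourages of $I$. Since $\cA$ is a $\mathrm C^*$-algebra containing $\ell_\infty(I)$, this is a coarse structure and $\cstu(I)\subseteq\cA$.

A normaliser $n\in\cA$ of $\ell_\infty(I)$ has at most one nonzero entry in each row and column, since $ne_{ii}n^*$ and $n^*e_{ii}n$ are diagonal. For $\varepsilon>0$, the indicator matrix of $\{(i,j)\mid|n_{ij}|\geq\varepsilon\}$ is the product of $n$ with a bounded diagonal matrix. So this set is an entourage, and the restriction of $n$ to it is within $\varepsilon$ of $n$. Thus $n\in\cstu(I)$, and $\cA=\cstu(I)$.

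By Theorem~\ref{thm:ulf}, $\Ad(U)=\Ad(uU_h)$ on $\cA$, for a bijection $h\colon I\to X$ and a unitary $u\in\cstu(X)$. Hence $D=u\ell_\infty(X)u^*$.
\end{proof}

\subsection{Automorphisms}

\begin{proof}[Proof of Theorem~\ref{thmi:out}]
Let $\cA$ be $\bu(X)$ or $\bql(X)$, according to the case. Each bijective coarse equivalence $h$ of $X$ gives an automorphism $\Ad(U_h)$ of $\cA$. It is inner if $h$ is close to the identity, since then $U_h^{\pm1}\in\cA$. So the homomorphism is well defined. It is surjective by Theorems~\ref{thm:metric} and~\ref{thm:ulf}.

Suppose $\Ad(U_h)=\Ad(u)$ with $u$ invertible in $\cA$. Then $u^{-1}U_h$ commutes with $\ell_\infty(X)$ and is therefore diagonal. So $U_h\in\cA$. As its nonzero entries equal $1$, its support is an entourage, and $h$ is close to the identity.
\end{proof}

\subsection{Concluding remarks}\label{ss:remarks}

\subsubsection{The limits of rigidity}
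Some hypothesis is needed in Problem~\ref{prob:main}. A similar failure for Roe algebras is noted in \cite{MV}. Call a coarse space \emph{locally finite} if all sections of its entourages are finite.

\begin{prop}\label{prop:example}
There are a metric space $X$ and a locally finite coarse space $Y$ which are not coarsely equivalent, although $\bu(X)=\bu(Y)$ for all $1<p<\infty$.
\end{prop}

\begin{proof}
Let $X$ be $\N=\{1,2,\dots\}$ with a bounded metric, so that $\bu(X)=\M_p(\N)$. Let $Y$ be $\N$ with all relations having finite rows and columns as entourages. Since $Y\times Y$ is not an entourage, $Y$ is not coarsely equivalent to $X$.

Let $a\in\M_p(\N)$ and $\varepsilon>0$. Choose $m_n>n$ so that the parts of the $n$th column and the $n$th row beyond position $m_n$ have norm at most $2^{-n}\varepsilon$, in $\ell_p$ and $\ell_{p'}$ respectively. Deleting all these parts changes $a$ by at most $2\varepsilon$, and leaves a matrix with finitely supported rows and columns. So $a\in\bu(Y)$.
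\end{proof}

\subsubsection{Two questions}
One natural case is covered neither by Theorem~\ref{thmi:main} nor by Proposition~\ref{prop:example}.

\begin{problem}
Are two locally finite coarse spaces with isomorphic uniform Roe algebras bijectively coarsely equivalent?
\end{problem}

For an isomorphism between the uniform Roe algebras of general metric spaces, we have shown only that the operator $u$ is quasi-local. Theorem~\ref{thm:ulf} places it in the uniform Roe algebra when the spaces are u.l.f., but its proof uses large entries of $T$, which need not exist in general.

\begin{problem}
Let $X$ be a metric space. Must a quasi-local unitary $u$ with $u\cstu(X)u^*=\cstu(X)$ belong to $\cstu(X)$?
\end{problem}

\end{document}
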